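# Homeomorphisms of $C_p$-spaces preserve the Lindelöf number and the covering dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ and $Y$ be Tychonoff spaces such that $C_p(Y)$ is homeomorphic to a retract of $C_p(X)$. We prove that $l(Y)\le l(X)$ and $\dim Y\le\dim X$, and that the Menger, Hurewicz and Rothberger properties pass from $X$ to $Y$. No linearity or uniform continuity is assumed. We also show that for a Cook continuum $M$ the finite powers of $C_p(M)$ are pairwise non-homeomorphic. The proofs combine the factorization method of Eysen and Valov with a notion of support for arbitrary continuous maps between function spaces.

## 1. Introduction

All spaces $X,Y$ are nonempty and Tychonoff. We write $C_p(X)$ for the space of continuous real functions on $X$ with the topology of pointwise convergence, and $C_p^*(X)$ for its subspace of bounded functions. The spaces $X$ and $Y$ are *$t$-equivalent* if $C_p(X)$ and $C_p(Y)$ are homeomorphic.

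The *Lindelöf number* $l(X)$ is the least infinite cardinal $\kappa$ such that every open cover of $X$ has a subcover of size at most $\kappa$. The covering dimension $\dim$ is defined by finite cozero covers, so that $\dim X=\dim\beta X$.

### The problems and previous results

**Is the Lindelöf property preserved by $t$-equivalence?** Velichko [19] proved that it is preserved by linear homeomorphisms of $C_p$-spaces, and Bouziad [4] extended this to all Lindelöf numbers. Arbit [1] treated uniform homeomorphisms for Lindelöf numbers greater than the continuum. For arbitrary homeomorphisms, the Arhangel'skii–Pytkeev theorem gives the invariance of $\sup_n l(X^n)$ (see [3]), but not of $l(X)$.

**Is the Menger property preserved by $t$-equivalence?** This is Arhangel'skii's Problem II.2.8 in [3]. Krupski [12] settled the linear case. The linear case for the Hurewicz property is due to Zdomskyy (see [12]).

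**Is dimension preserved by $t$-equivalence?** This is Arhangel'skii's Problem 20 in [2]. The answer is positive for linear homeomorphisms (Pestov [18]) and for uniform homeomorphisms (Gul'ko [9]). Building on work of Cauty [5], Marciszewski [15] proved that $t$-equivalence preserves countable-dimensionality of metrizable spaces; see also [10, 17].

A positive answer, with a decomposition like Theorem A(d) below, was announced in Krupski's preprint [11]. The argument in the version cited has a gap. Assertion (2) of its Section 4 says that the union of all minimal supports of a point has exactly $p$ elements. The definition preceding it gives only a subfamily of supports whose union has $p$ elements, and the subsequent $F_\sigma$ decomposition depends on the equality. I know of no repaired version, and the recent paper [14] still quotes the theorems of Pestov and Gul'ko. We use no result of [11].

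**Is $C_p(X)$ homeomorphic to its square for every infinite compact metrizable $X$?** This question is also due to Arhangel'skii; see [13, Question 5.1]. Krupski and Marciszewski [13] found a noncompact metrizable counterexample. Van Mill, Pelant and Pol [16] showed that, for a Cook continuum $M$, distinct finite powers of $C_p(M)$ are not *uniformly* homeomorphic.

### Results

We answer the first three questions positively and the fourth negatively. Let $D(X)$ denote either $C(X)$ or $C^*(X)$, and let $D_p(X)$ be this set with the pointwise topology. The choices for $X$ and $Y$ are independent.

**Theorem A.** *Suppose that $D_p(Y)$ is homeomorphic to a retract of $D_p(X)$. Then:*

- **(a)** $l(Y)\le l(X)$.
- **(b)** $\dim Y\le\dim X$.
- **(c)** *If $X$ is Menger, Hurewicz or Rothberger, then $Y$ has the same property.*
- **(d)** *If $X$ and $Y$ are separable and metrizable, then $Y$ is a countable union of closed subspaces, each homeomorphic to a closed subspace of $X$.*

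In particular, $t$-equivalent spaces have the same Lindelöf number and the same dimension. The spaces $C_p(2^\omega)$, $C_p([0,1])$, $C_p([0,1]^2),\dots$ are therefore pairwise non-homeomorphic.

A *Cook continuum* is a nondegenerate metrizable continuum $M$ such that every continuous map from a subcontinuum of $M$ into $M$ is either constant or the inclusion. Such continua exist [6].

**Theorem B.** *Let $M$ be a Cook continuum and let $m,n\ge1$. If $C_p(M)^m$ and $C_p(M)^n$ are homeomorphic, then $m=n$.*

### Method

We follow the strategy of Eysen and Valov [8], which builds on [9, 18]. One extends functions to Čech–Stone compactifications and closes small families of functions under the given map. One then passes to the compact quotients that these families define, and covers the image of $Y$ by compact sets on which supports vary continuously.

The supports in [8] require linearity or uniform continuity. We replace them by *pivots*. Suppose that two finite lists of conditions on the values of $f$ force incompatible conclusions about $h(f)(y)$. Then the two lists must conflict at some point. If they conflict at exactly one point, that point turns out to be a continuous function of $y$ on a compact set.

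The starting observation is analogous to the fact in decision-tree complexity that every $0$-certificate conflicts with every $1$-certificate. Closed sets of supporting tuples in $(\beta X)^n\times\beta Y$ were used by Okunev [17]. Minimal supports, and the composition of the supports of a map and its inverse, appear in [15].

## 2. Pivots

Put $\overline{\mathbb R}=[-\infty,\infty]$. A *rational interval* is a bounded nondegenerate interval with rational endpoints.

A *frame* is a triple $(K,X,E)$, where $K$ is compact Hausdorff, $X$ is dense in $K$, and $E$ is a set of continuous functions $K\to\overline{\mathbb R}$ that are finite on $X$, such that:

> **(R)** For any distinct $a_1,\dots,a_n\in K$ and nonempty open intervals $U_1,\dots,U_n\subset\mathbb R$, some $f\in E$ satisfies $f(a_i)\in U_i$ for all $i$.

We give $E$ the topology of pointwise convergence **on $X$**.

In this section, fix frames $(K,X,E)$ and $(L,Y,F)$ and a continuous map $h:E\to F$. We write $hf$ for $h(f)$.

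A *pattern* $\pi$ consists of an integer $m\ge0$, open rational intervals $I,J,I_1,\dots,I_m$, and **disjoint** closed rational intervals $V,W$. There are countably many patterns.

A *scheme on $K$* is a tuple $\sigma=(\pi;A_0,\dots,A_m)$, where $\pi$ is a pattern and $A_0,\dots,A_m$ are **pairwise disjoint** closed subsets of $K$. It is an *$\mathcal A$-scheme* if all the $A_i$ belong to the family $\mathcal A$.

Fix such a scheme. Let $a=(a_0,\dots,a_m)\in K^{m+1}$ and $y\in L$. We say that $f\in E$ *refutes* $(a,y)$ if $f(a_i)\in I_i$ for $1\le i\le m$ and

$$\big(f(a_0)\in I\text{ and }hf(y)\notin V\big)\quad\text{or}\quad\big(f(a_0)\in J\text{ and }hf(y)\notin W\big).$$

For fixed $f$, this is an open condition on $(a,y)$. Hence, for every $G\subset E$, the set

$$Z_\sigma(G)=\{(a,y)\in A_0\times\dots\times A_m\times L:\ \text{no }f\in G\text{ refutes }(a,y)\}$$

is compact. It decreases as $G$ grows, and $Z_\sigma(E)$ is the intersection of the sets $Z_\sigma(G)$ with $G$ finite. Let $P_\sigma$ be the projection of $Z_\sigma(E)$ to $L$. It is compact and may be empty.

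**Lemma 2.1.**

1. *There is a continuous map $u_\sigma:P_\sigma\to K$ such that $a_0=u_\sigma(y)$ whenever $(a,y)\in Z_\sigma(E)$.*
2. $u_\sigma(P_\sigma\cap Y)\subset X$.

We call $u_\sigma(y)$ a *pivot* of $y$.

*Proof.* (1) Suppose that $(a,y),(b,y)\in Z_\sigma(E)$ and $a_0\ne b_0$. Since the $A_i$ are disjoint, the only possible coincidences among the coordinates of $a$ and $b$ are $a_i=b_i$ with $i\ge1$. By (R), there is $f\in E$ with

$$f(a_0)\in I,\qquad f(b_0)\in J,\qquad f(a_i),f(b_i)\in I_i\quad(1\le i\le m).$$

Since $f$ does not refute $(a,y)$, we have $hf(y)\in V$. Since it does not refute $(b,y)$, we have $hf(y)\in W$. This contradicts $V\cap W=\emptyset$.

Thus $u_\sigma$ is well defined. Its graph is a continuous image of $Z_\sigma(E)$ and so is compact. Therefore $u_\sigma$ is continuous.

(2) Suppose that $(a,y)\in Z_\sigma(E)$, $y\in Y$ and $a_0\notin X$. Choose $f\in E$ with $f(a_0)\in I$ and $f(a_i)\in I_i$ for $i\ge1$. Then $hf(y)\in V$, so $hf(y)\notin W$.

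Because $y\in Y$, the function $f'\mapsto hf'(y)$ is continuous on $E$. So there are a finite $S\subset X$ and $\delta>0$ such that $hf'(y)\notin W$ whenever $|f'-f|<\delta$ on $S$.

The set $S\cup\{a_1,\dots,a_m\}$ does not contain $a_0$, and $f$ is finite on it. By (R), there is $f'\in E$ with $|f'-f|<\delta$ on $S$, with $f'(a_i)\in I_i$ for $i\ge1$, and with $f'(a_0)\in J$. This $f'$ refutes $(a,y)$, a contradiction. ∎

A family $\mathcal A$ of closed subsets of $K$ is *separating for $(K,X)$* if, for any distinct $x_0,\dots,x_m\in X$, there are pairwise disjoint $A_0,\dots,A_m\in\mathcal A$ with $x_i\in A_i$. The next lemma shows that the pivots of $y$ control the value $hf(y)$.

**Lemma 2.2.** *Let $\mathcal A$ be separating for $(K,X)$. Let $y\in Y$ and $f_0\in E$, and let $V$ be a closed rational interval with $hf_0(y)\in\operatorname{int}V$. Then there are $n\ge0$, distinct points $x_1,\dots,x_n\in X$, and open rational intervals $U_i\ni f_0(x_i)$ such that*

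$$f\in E,\quad f(x_i)\in U_i\ \ (1\le i\le n)\quad\Longrightarrow\quad hf(y)\in V,\tag{2.1}$$

*and each $x_i$ equals $u_\sigma(y)$ for some $\mathcal A$-scheme $\sigma$ with $y\in P_\sigma$.*

*Proof.* By continuity, there are distinct points $x_i\in X$ and open rational intervals $U_i\ni f_0(x_i)$ satisfying (2.1). Choose them with $n$ as small as possible. If $n=0$, we are done. Otherwise, by symmetry, it suffices to treat $x_n$.

By minimality, there is $f_1\in E$ with $f_1(x_i)\in U_i$ for $i<n$ and $hf_1(y)\notin V$. Choose a closed rational interval $W$, disjoint from $V$, with $hf_1(y)\in\operatorname{int}W$.

Put $a_0=x_n$ and $a_i=x_i$ for $1\le i<n$. By continuity at $f_1$, we can extend this list to distinct points $a_0,\dots,a_m\in X$ and choose open rational intervals $J\ni f_1(a_0)$ and $I_i\ni f_1(a_i)$ such that, for $f\in E$,

$$f(a_0)\in J,\quad f(a_i)\in I_i\ \ (1\le i\le m)\quad\Longrightarrow\quad hf(y)\in W.$$

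Shrinking the intervals, we may assume that $I_i\subset U_i$ for $1\le i<n$. Put $I=U_n$. Then (2.1) gives

$$f(a_0)\in I,\quad f(a_i)\in I_i\ \ (1\le i\le m)\quad\Longrightarrow\quad hf(y)\in V.$$

Choose pairwise disjoint $A_i\in\mathcal A$ with $a_i\in A_i$. For the resulting scheme $\sigma$, the two implications say that $(a,y)\in Z_\sigma(E)$. Hence $x_n=u_\sigma(y)$. ∎

Now suppose also that $k:F\to E$ is continuous and $h\circ k=\mathrm{id}_F$. For a scheme $\tau$ on $L$ and $G\subset F$, denote the corresponding objects for $k$ by

$$Z'_\tau(G)\subset L^{m+1}\times K,\qquad Q_\tau\subset K,\qquad v_\tau:Q_\tau\to L.$$

Put

$$R_{\sigma\tau}=\{y\in P_\sigma:\ u_\sigma(y)\in Q_\tau\text{ and }v_\tau(u_\sigma(y))=y\}.$$

**Proposition 2.3.**

1. *Each $R_{\sigma\tau}$ is compact, and $u_\sigma$ maps $R_{\sigma\tau}\cap Y$ homeomorphically onto a closed subset of $X$.*
2. *Let $\mathcal A$ and $\mathcal B$ be separating for $(K,X)$ and $(L,Y)$, respectively. Then the sets $R_{\sigma\tau}$, with $\sigma$ an $\mathcal A$-scheme and $\tau$ a $\mathcal B$-scheme, cover $Y$.*

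*Proof.* (1) The set $R=R_{\sigma\tau}$ is closed in $P_\sigma$, and $u_\sigma$ is injective on it. So $u_\sigma|R$ is an embedding with compact image. Lemma 2.1(2), applied to both $h$ and $k$, gives $u_\sigma(R\cap Y)=u_\sigma(R)\cap X$.

(2) Let $y\in Y$. Fix $g_0\in F$ and a closed rational interval $V$ with $g_0(y)\in\operatorname{int}V$. Apply Lemma 2.2 to $f_0=kg_0$ to obtain points $x_i$ and intervals $U_i$. Choose closed rational intervals $V_i\subset U_i$ with $kg_0(x_i)\in\operatorname{int}V_i$.

Next apply Lemma 2.2 to $k$, $x_i$, $g_0$ and $V_i$, for each $i$. We obtain finite sets $T_i\subset Y$ and $\delta>0$ with two properties:

- every point of $T_i$ has the form $v_\tau(x_i)$ for a $\mathcal B$-scheme $\tau$;
- if $g\in F$ and $|g-g_0|<\delta$ on $T_i$, then $kg(x_i)\in V_i$.

Suppose that $y\notin\bigcup_iT_i$. By (R), some $g\in F$ satisfies $|g-g_0|<\delta$ on $\bigcup_iT_i$ and $g(y)\notin V$. Then $kg(x_i)\in U_i$ for all $i$. By (2.1), $g(y)=h(kg)(y)\in V$, a contradiction.

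Hence $y=v_\tau(x_i)$ for some $i$ and some $\mathcal B$-scheme $\tau$. Since $x_i=u_\sigma(y)$ for an $\mathcal A$-scheme $\sigma$, we have $y\in R_{\sigma\tau}$. ∎

## 3. Passing to small frames

In Sections 3–5 we assume the hypothesis of Theorem A. Thus we have continuous maps

$$h:D_p(X)\to D_p(Y),\qquad k:D_p(Y)\to D_p(X),\qquad h\circ k=\mathrm{id}.$$

Identify each function with its continuous $\overline{\mathbb R}$-valued extension to the Čech–Stone compactification. Then $(\beta X,X,D(X))$ and $(\beta Y,Y,D(Y))$ are frames. We call them the *large frames*.

For nonempty $G\subset D(X)$, let $p_G:\beta X\to\overline{\mathbb R}^{G}$ be the diagonal map, and put $K_G=p_G(\beta X)$ and $X_G=p_G(X)$. We regard each $f\in G$ also as the corresponding coordinate function on $K_G$. The topology on $G$ of pointwise convergence on $X_G$ is then exactly the topology inherited from $D_p(X)$. For $G\subset D(Y)$, define $q_G$, $L_G$ and $Y_G$ in the same way.

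For $G\subset D(Y)$, let $\mathcal B(G)$ consist of all finite intersections of sets $g^{-1}(V)\subset\beta Y$, where $g\in G$ and $V$ is a closed rational interval. The following facts are immediate:

- $|\mathcal B(G)|\le\max(|G|,\aleph_0)$;
- $B=q_G^{-1}(q_G(B))$ for every $B\in\mathcal B(G)$;
- finitely many points of $Y$ with distinct images under $q_G$ lie in pairwise disjoint members of $\mathcal B(G)$.

In particular, $\{q_G(B):B\in\mathcal B(G)\}$ is separating for $(L_G,Y_G)$. The same construction applies to $X$.

*Proof of Theorem A(d).* Choose a countable $G\subset C^*(Y)$ that separates the points of $Y$. Then $\mathcal B(G)$ is a countable separating family for $(\beta Y,Y)$. There is likewise one for $(\beta X,X)$. These families give only countably many schemes, so Proposition 2.3 for the large frames proves the assertion. ∎

Let $\kappa$ be an infinite cardinal. A *$\kappa$-operation* on a set $D$ assigns to every nonempty $G\subset D$ of size at most $\kappa$ a subset of $D$ that contains $G$ and has size at most $\kappa$. The next lemma is our version of the construction in [8, Section 3].

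**Lemma 3.1.** *Let $\Phi$ and $\Psi$ be $\kappa$-operations on $D(X)$ and $D(Y)$, and let $F_0\subset D(Y)$ be nonempty with $|F_0|\le\kappa$. There are increasing sequences $(E_j)_{j\ge0}$ and $(F_j)_{j\ge0}$ of nonempty subsets of $D(X)$ and $D(Y)$, each of size at most $\kappa$, with unions $E$ and $F$, such that:*

1. *$\Phi(E_j)\subset E_{j+1}$ and $\Psi(F_j)\subset F_{j+1}$ for all $j$;*
2. *$h(E)\subset F$ and $k(F)\subset E$;*
3. *$(K_E,X_E,E)$ and $(L_F,Y_F,F)$ are frames.*

*Proof.* If $G\subset D(X)$ is nonempty and $|G|\le\kappa$, then $K_G$ has weight at most $\kappa$. So $C(K_G)$ has a norm-dense subset of size at most $\kappa$. Let $G^+$ consist of $G$ and the compositions of the members of this subset with $p_G$. Define $G^+$ similarly for $G\subset D(Y)$. Put $E_0=\{0\}$ and

$$E_{j+1}=E_j^+\cup\Phi(E_j)\cup k(F_j),\qquad F_{j+1}=F_j^+\cup\Psi(F_j)\cup h(E_j).$$

Only (R) needs checking. Finitely many distinct points of $K_E$ have distinct projections to some $K_{E_j}$. Some member of the chosen dense subset of $C(K_{E_j})$ takes values in the prescribed open intervals at these projections. It gives the required element of $E_j^+\subset E$. The argument for $F$ is the same. ∎

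We call the frames in (3) the *small frames*. The restrictions of $h$ and $k$ are continuous maps between them, so Proposition 2.3 applies to them.

## 4. The Lindelöf number

*Proof of Theorem A(a).* Put $\kappa=l(X)$. Let $\mathcal U$ be a family of open subsets of $\beta Y$ that covers $Y$. We must find a subfamily of size at most $\kappa$ that covers $Y$. In this proof, $Z'_\tau(G)$ always refers to $k$ and the large frames.

**Claim.** *For every scheme $\tau$ on $\beta Y$ there are $G_\tau\subset D(Y)$ and $\mathcal U_\tau\subset\mathcal U$, both of size at most $\kappa$, such that*

$$(b,x)\in Z'_\tau(G_\tau),\quad x\in X\quad\Longrightarrow\quad b_0\in\bigcup\mathcal U_\tau.\tag{4.1}$$

For finite $G\subset D(Y)$ and finite $\mathcal W\subset\mathcal U$, put

$$N(G,\mathcal W)=\Big\{(b,x)\in Z'_\tau(G):\ b_0\notin\bigcup\mathcal W\Big\}.$$

These compact sets form a downward directed family. Their intersection consists of the pairs $(b,x)\in Z'_\tau(D(Y))$ with $b_0\notin\bigcup\mathcal U$.

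Fix $x\in X$. By Lemma 2.1(2) for $k$, every $(b,x)\in Z'_\tau(D(Y))$ has $b_0\in Y\subset\bigcup\mathcal U$. So the intersection contains no pair with last coordinate $x$. By compactness, some $N(G_x,\mathcal W_x)$ contains no such pair. Let $O_x$ be the complement in $\beta X$ of the projection of $N(G_x,\mathcal W_x)$. It is an open neighborhood of $x$.

Choose $S\subset X$ with $|S|\le\kappa$ and $X\subset\bigcup_{s\in S}O_s$, and put

$$G_\tau=\bigcup_{s\in S}G_s,\qquad\mathcal U_\tau=\bigcup_{s\in S}\mathcal W_s.$$

Let $(b,x)\in Z'_\tau(G_\tau)$ with $x\in X$, and choose $s\in S$ with $x\in O_s$. Then $(b,x)$ belongs to $Z'_\tau(G_s)$ but not to $N(G_s,\mathcal W_s)$. Hence $b_0\in\bigcup\mathcal W_s$, which proves the claim.

Now define a $\kappa$-operation on $D(Y)$ by

$$\Psi(G)=G\cup\bigcup\{G_\tau:\ \tau\text{ is a }\mathcal B(G)\text{-scheme}\}.$$

Apply Lemma 3.1 with this $\Psi$, with $\Phi$ the identity, and with $F_0=\{0\}$. Write $p=p_E$ and $q=q_F$. Every $\mathcal B(F)$-scheme $\tau$ is a $\mathcal B(F_j)$-scheme for some $j$, and so $G_\tau\subset F$. The family

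$$\mathcal U'=\bigcup\{\mathcal U_\tau:\ \tau\text{ is a }\mathcal B(F)\text{-scheme}\}$$

has size at most $\kappa$. We show that it covers $Y$.

Let $y\in Y$. Apply Proposition 2.3 to the small frames and the point $q(y)\in Y_F$. It shows that $q(y)$ is a pivot, for $k|F$, of a point of $X_E$. More precisely, there are

- a point $x\in X$,
- a scheme $(\pi;q(B_0),\dots,q(B_m))$ on $L_F$ with $B_i\in\mathcal B(F)$, and
- points $c_i\in q(B_i)$ with $c_0=q(y)$,

such that no $g\in F$ refutes $(c,p(x))$.

Put $b_0=y$, and choose $b_i\in q^{-1}(c_i)$ for $1\le i\le m$. Since $B_i=q^{-1}(q(B_i))$, we have $b_i\in B_i$ for all $i$, and $\tau=(\pi;B_0,\dots,B_m)$ is a $\mathcal B(F)$-scheme on $\beta Y$.

For $g\in F$ we have $g(b_i)=g(c_i)$. We also have $kg(x)=kg(p(x))$, because $kg\in E$. So no $g\in F$ refutes $(b,x)$, that is,

$$(b,x)\in Z'_\tau(F)\subset Z'_\tau(G_\tau).$$

By (4.1), $y=b_0\in\bigcup\mathcal U_\tau\subset\bigcup\mathcal U'$. ∎

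## 5. Dimension and selective covering properties

We use the subspace and countable closed sum theorems for the dimension of separable metrizable spaces, and two further results from [7].

- **Mardešić's factorization theorem** [7, Theorem 3.4.1]. A continuous map from a compact Hausdorff space of dimension at most $n$ to a metrizable compactum factors through a continuous surjection onto a metrizable compactum of dimension at most $n$.
- **The inverse limit theorem** [7, Theorem 3.4.11]. An inverse limit of compact Hausdorff spaces of dimension at most $n$ has dimension at most $n$.

**Proposition 5.1.** *Let $\varphi$ be a continuous map from $Y$ to a separable metrizable space. There are continuous surjections $p:X\to X'$ and $q:Y\to Y'$ onto separable metrizable spaces such that:*

1. *$\varphi=\varphi'\circ q$ for a continuous map $\varphi'$;*
2. $\dim X'\le\dim X$;
3. *$Y'$ is a countable union of closed subspaces, each homeomorphic to a closed subspace of $X'$.*

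*Proof.* Embed the range of $\varphi$ in $[0,1]^\omega$, and let $F_0\subset C^*(Y)$ be the set of coordinates of $\varphi$.

If $\dim X=\infty$, let $\Phi$ be the identity. If $\dim X=n<\infty$, define $\Phi$ as follows. Given a nonempty countable $G\subset D(X)$, factor $p_G$ through a continuous surjection $s:\beta X\to T$, where $T$ is a metrizable compactum with $\dim T\le n$. Choose a countable subset of $C(T)$ that separates points. Let $\Phi(G)$ consist of $G$ and the compositions of these functions with $s$. Then $K_{\Phi(G)}$ is homeomorphic to $T$.

Apply Lemma 3.1 with $\kappa=\aleph_0$ and $\Psi$ the identity. Put $X'=X_E$ and $Y'=Y_F$, and let $p$ and $q$ be the restrictions of $p_E$ and $q_F$.

Assertion (1) holds because $F_0\subset F$.

For (2), suppose that $\dim X=n<\infty$. The sets $\Phi(E_j)$ increase and have union $E$, so $K_E$ is the inverse limit of the spaces $K_{\Phi(E_j)}$. Since $K_E$ is metrizable, $\dim X'\le\dim K_E\le n$.

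Finally, both small frames have countable separating families, so (3) follows from Proposition 2.3. ∎

*Proof of Theorem A(b).* Assume that $\dim X=n<\infty$. Let $\{Y\setminus g_i^{-1}(0):i\le r\}$ be a finite cozero cover of $Y$. Apply Proposition 5.1 to $\varphi=(g_1,\dots,g_r)$. By the subspace and countable closed sum theorems, $\dim Y'\le n$.

The given cover is the preimage under $q$ of a finite open cover of $Y'$. That cover has a finite open refinement in which each point belongs to at most $n+1$ members. Open subsets of $Y'$ are cozero sets, so the preimage of this refinement is a cozero refinement of the given cover with the same bound. Hence $\dim Y\le n$. ∎

A space is *Menger* if, for every sequence $(\mathcal U_n)$ of open covers, there are finite $\mathcal V_n\subset\mathcal U_n$ such that $\bigcup_n\mathcal V_n$ is a cover. It is *Rothberger* if each $\mathcal V_n$ can be chosen to have at most one member. It is *Hurewicz* if the finite families $\mathcal V_n$ can be chosen so that each point lies in $\bigcup\mathcal V_n$ for all but finitely many $n$. Each of these properties implies the Lindelöf property and is preserved by continuous images, closed subspaces and countable unions.

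*Proof of Theorem A(c).* Suppose that $X$ has one of the three properties, and let $(\mathcal U_n)$ be a sequence of open covers of $Y$. By part (a), $Y$ is Lindelöf. After passing to refinements, we may assume that

$$\mathcal U_n=\{Y\setminus g_{ni}^{-1}(0):i\in\omega\}$$

with continuous $g_{ni}:Y\to[0,1]$.

Apply Proposition 5.1 to $\varphi=(g_{ni})_{n,i}$. The space $X'$ has the property, being a continuous image of $X$. By assertion (3) of that proposition, so does $Y'$. Each $\mathcal U_n$ is the preimage under $q$ of an open cover of $Y'$. Make the required selections in $Y'$ and pull them back. ∎

## 6. Powers of $C_p(M)$

Let $M$ be a Cook continuum. We identify $C_p(M)^m$ with both $C_p(M,\mathbb R^m)$ and $C_p(M\times\{1,\dots,m\})$. We write $|\cdot|$ for the maximum norm.

**Lemma 6.1.** *Let $h:C_p(M,\mathbb R^m)\to C_p(M,\mathbb R^n)$ be continuous with $h(0)=0$. Let $\varepsilon>0$, and let $C\subset M$ be a nondegenerate continuum. There are a nondegenerate continuum $C'\subset C$, a finite set $A\subset M$ and $\delta>0$ such that*

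$$t\in C',\quad|f|<\delta\text{ on }A\cup\{t\}\quad\Longrightarrow\quad|hf(t)|<\varepsilon.$$

*Proof.* We may treat the $n$ coordinates of $h$ one after another, shrinking the continuum each time. So assume that $n=1$.

Use Section 2 with $K=X=M\times\{1,\dots,m\}$, $L=Y=M$, $E=C(X)$ and $F=C(Y)$. Fix a countable separating family $\mathcal A$ for $(K,X)$ and a rational $\varepsilon'\in(0,\varepsilon)$.

For $\mathcal A$-schemes $\sigma_1,\dots,\sigma_r$, where $r\ge0$, and a rational $\delta>0$, consider the set of all $t\in M\cap\bigcap_iP_{\sigma_i}$ such that, for every $f\in C(X)$,

$$|f(u_{\sigma_i}(t))|<\delta\ \ (1\le i\le r)\quad\Longrightarrow\quad|hf(t)|\le\varepsilon'.$$

This set is closed, because for fixed $f$ the failure of the implication is a relatively open condition on $t$. By Lemma 2.2 with $f_0=0$, these countably many sets cover $M$.

By Baire's theorem, one of them contains a nonempty relatively open subset of $C$. Every nonempty open subset of a nondegenerate continuum contains a nondegenerate continuum (Janiszewski's theorem). So this set contains a nondegenerate continuum $C'\subset C$.

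Each of the corresponding maps $u_{\sigma_i}$ sends $C'$ into a single copy $M\times\{j\}$. It is therefore either constant on $C'$ or equal there to $t\mapsto(t,j)$. Let $A$ consist of the $M$-coordinates of the constant values. ∎

The remaining argument develops the connectedness argument of [13, Section 4].

*Proof of Theorem B.* Let $h:C_p(M,\mathbb R^m)\to C_p(M,\mathbb R^n)$ be a homeomorphism. After a translation, we may assume that $h(0)=0$. Put $k=h^{-1}$.

Apply Lemma 6.1 first to $h$, and then to $k$ on the resulting continuum. We obtain a nondegenerate continuum $C$, finite sets $A_1,B_1\subset M$, and $\delta,\eta>0$ such that, for all $t\in C$,

$$|f|<\delta\text{ on }A_1\cup\{t\}\quad\Longrightarrow\quad|hf(t)|<1,\tag{6.1}$$

$$|g|<\eta\text{ on }B_1\cup\{t\}\quad\Longrightarrow\quad|kg(t)|<\delta.\tag{6.2}$$

By continuity of $h$ at $0$, there are a finite $A\supset A_1$ and $\gamma\in(0,\delta]$ such that $|f|<\gamma$ on $A$ implies $|hf|<\eta$ on $B_1$. By continuity of $k$ at $0$, there is a finite $B\subset M$ such that $g|B=0$ implies $|kg|<\gamma$ on $A$.

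Choose $t\in C\setminus(A\cup B)$ and $\psi\in C(M)$ with $\psi(t)=1$ and $\psi=0$ on $A\cup B$. Put

$$S=\{s\in\mathbb R^n:|s|=1\},\qquad\Omega=\{z\in\mathbb R^m:|z|\ge\delta\},$$

$$N=\{f\in C(M,\mathbb R^m):\ |f|<\gamma\text{ on }A\text{ and }f(t)\in\Omega\}.$$

We make two observations.

- *If $s\in S$, then $k(\psi s)\in N$.* Indeed, $|k(\psi s)|<\gamma$ on $A$ by the choice of $B$. If also $|k(\psi s)(t)|<\delta$, then (6.1) would give $|s|<1$.
- *If $f\in N$, then $hf(t)\ne0$.* Otherwise $|hf|<\eta$ on $B_1\cup\{t\}$, and (6.2) would give $|f(t)|<\delta$.

Since $\psi z\in N$ for $z\in\Omega$, we obtain continuous maps

$$\alpha:S\to\Omega,\quad\alpha(s)=k(\psi s)(t),\qquad\qquad\theta:\Omega\to\mathbb R^n\setminus\{0\},\quad\theta(z)=h(\psi z)(t).$$

The functions $k(\psi s)$ and $\psi\,\alpha(s)$ belong to $N$ and agree at $t$. Hence the segment between them lies in $N$. It follows that

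$$(s,\lambda)\longmapsto h\big((1-\lambda)\,k(\psi s)+\lambda\,\psi\,\alpha(s)\big)(t),\qquad\lambda\in[0,1],$$

is a homotopy in $\mathbb R^n\setminus\{0\}$ from the inclusion of $S$ to $\theta\circ\alpha$.

The inclusion induces a nonzero map on reduced homology in degree $n-1$. Therefore $\widetilde H_{n-1}(\Omega;\mathbb Z)\ne0$. Since $\Omega$ is homotopy equivalent to the $(m-1)$-sphere, $m=n$. ∎
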